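# The sharp Cartan–Nochka theorem for fixed and moving hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a truncated second main theorem for a meromorphic map $\mathbb C^m\to\mathbb P^M$ and an arbitrary family of slowly moving hypersurfaces. Its constant improves Quang's bound $(n+1)\Delta_f$, where $n$ is the algebraic dimension of the map. For hypersurfaces in $N$-subgeneral position it gives the optimal constant $2N-n+1$, in every dimension and with no Bézout hypothesis. This removes the factor $3/2$ from theorems of Heier–Levin and Cai–Yang. The proof constructs Nochka weights from the Chow form, and it also gives the Diophantine analogue.

## 1. Introduction

### 1.1. Setting

Let $\mathcal M$ be the field of meromorphic functions on $\mathbb C^m$. Let $f:\mathbb C^m\to\mathbb P^M$ be a nonconstant meromorphic map with reduced representation $\mathbf f=(f_0,\dots,f_M)$ and characteristic $T_f(r)$. We write $N^{[L]}(r,g)$ for the counting function of the zeros of $g$, truncated at level $L$. The sign $\|$ means "for all $r\ge1$ outside a set of finite measure". A function $\xi\in\mathcal M$ is *small* if $\|\ T(r,\xi)=o(T_f(r))$.

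Let $Q_1,\dots,Q_q$ be homogeneous polynomials of degrees $d_i\ge1$ with small coefficients, such that $Q_i(\mathbf f)\not\equiv0$. Repetitions are allowed. We divide each $Q_i$ by one of its nonzero coefficients, which changes the counting functions by $o(T_f)$. Let $\mathcal K$ be the field generated over $\mathbb C$ by the resulting coefficients.

Let $X\subset\mathbb P^M(\overline{\mathcal K})$ be the zero set of all forms $P$ over $\mathcal K$ with $P(\mathbf f)\equiv0$. It is irreducible over $\mathcal K$. Put $n=\dim X$. A meromorphic function that is algebraic over $\mathcal K$ is small, so $n\ge1$. For fixed hypersurfaces, $X$ is the Zariski closure of the image of $f$.

For $A\subset[q]=\{1,\dots,q\}$ put
$$X_A=X\cap\{Q_i=0\ \text{for all } i\in A\},\qquad \rho(A)=n-\dim X_A\qquad(\dim\varnothing=-1).$$
Call $A$ *incident* if $X_A\neq\varnothing$. The family is in *$N$-subgeneral position* if $q>N$ and no incident set has more than $N$ elements. This holds in particular if the family is in weakly $N$-subgeneral position on some variety containing the image of $f$. The *distributive constant* is
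$$\Delta_f=\max\{|A|/\rho(A): A\neq\varnothing\text{ incident}\}.$$

In [Q], dimensions are computed after evaluating the coefficients at a generic $z\in\mathbb C^m$. This gives the same numbers. Indeed, the equations of $X_A$ are defined over a finitely generated $\mathbb C$-subalgebra $R\subset\mathcal K$. The fibre dimension is constant over a nonempty open subset of $\operatorname{Spec}R$, and evaluation at $z$ lands in that subset for $z$ outside a proper analytic set. So $n$ and $\Delta_f$ are the numbers $n_f$ and $\Delta_f$ of [Q].

### 1.2. Previous results

The problem is to find the least $C$ such that, for all $\varepsilon>0$,
$$\|\quad(q-C-\varepsilon)T_f(r)\le\sum_i d_i^{-1}N(r,Q_i(\mathbf f)).$$

For linearly nondegenerate maps to $\mathbb P^n$ and hyperplanes in $N$-subgeneral position, the answer is $2N-n+1$. This is due to Nochka [No], and to Ru–Stoll [RS] for moving hyperplanes. For hypersurfaces the following values of $C$ were known.

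* In general position on $X$, one has $C=n+1$ (Ru [Ru]; Dethloff–Tan [DT] for moving targets).
* For $m=1$ and fixed hypersurfaces in general position in $\mathbb P^M$, Eremenko–Sodin [ES] obtained $C=2M$ for every nonconstant curve, without truncation.
* For arbitrary moving families, Quang [Q] obtained $C=(n+1)\Delta_f$. In $N$-subgeneral position this can equal $(N-n+1)(n+1)$.
* For $m=1$ and fixed targets in $N$-subgeneral position, Heier–Levin [HL] obtained $C=\frac32(2N-n+1)$ under the *Bézout hypothesis* $\rho(A\cup B)\le\rho(A)+\rho(B)$. They obtained $2N-n+1$ for $X=\mathbb P^n$ with $n\le3$, and in some other cases of dimension at most $3$. Cai–Yang [CY] extended the bound with the factor $\frac32$ to moving targets.
* Also under the Bézout hypothesis, Quang–Chi [QC] proved truncated inequalities for moving targets with $C=3N-1$. For maps into a variety $V$ they obtained $C=(3\dim V-1)\Delta_V$, where $\Delta_V$ is the distributive constant on $V$. As reported in [QC], Shi, Yan and Yu obtained $C=2M$ for moving targets in general position, assuming the Bézout hypothesis and $M\le8$.
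* For fixed targets and under a weaker Bézout hypothesis, Dethloff–Quang [DQ] obtained a truncated inequality with $C=\lfloor\lambda+\frac12\rfloor+\lambda(n+1)$, where $\lambda=(N-n+2)/2$. They record $2N-n+1$ as the expected value.

### 1.3. New results

Following [HL], we allow weights $a_1,\dots,a_q>0$. For a vector $a$ write $a(A)=\sum_{i\in A}a_i$.

An ordered pair $(A,B)$ of incident sets is *separated* if $A\cup B$ is not incident. Both sets are then nonempty. Define
$$\Gamma=\max_{(A,B)\text{ separated}}\ \min\left\{a(A\cup B),\ \ (n+1)\frac{a(A)}{\rho(A)},\ \ a(A)+\bigl(n+1-\rho(A)\bigr)\frac{a(B)}{\rho(B)}\right\}.\tag{1}$$
Separated pairs exist unless $[q]$ is incident. In that case put $\Gamma=a([q])$.

**Theorem 1.1.** *For every $\varepsilon>0$,*
$$\Big\|\quad\Big(\sum_{i=1}^q a_i-\Gamma-\varepsilon\Big)T_f(r)\le\sum_{i=1}^q\frac{a_i}{d_i}\,N^{[L]}(r,Q_i(\mathbf f)).$$
*To specify $L$, put $d=\operatorname{lcm}(d_1,\dots,d_q)$, $D=d^n\deg X$, and*
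$$k=\lceil2\Gamma/\varepsilon\rceil+2,\quad u=k(n+1)(2n+1)D,\quad H_0=D\binom{u+n}{n},\quad\kappa=H_0\binom{u+q-1}{u}.$$
*Then one may take $L=H_0\binom{(k+1)\kappa}{\kappa}-1$. For fixed hypersurfaces one may take $L=H_0-1$.*

The constant $\Gamma$ is easy to estimate.

**Proposition 1.2.** *Let $\sigma,E\ge0$, and suppose that $a(A)\le\sigma\rho(A)+E$ for every incident $A$. Then*
$$\Gamma\le(n+1)\sigma+2E.$$

*Proof.* This is clear if $[q]$ is incident. Otherwise let $(A,B)$ be separated. If $\rho(A)+\rho(B)\le n+1$, the first term in (1) is at most $a(A)+a(B)\le(n+1)\sigma+2E$. If not, then $\theta=(n+1-\rho(A))/\rho(B)$ lies in $(0,1)$. The third term is then $a(A)+\theta a(B)\le(n+1)\sigma+(1+\theta)E$. ∎

**Corollary 1.3.** *Take all $a_i=1$.*

**(a)** *One has $\Gamma\le(n+1)\Delta_f$. The inequality is strict unless there is a separated pair with $|A|/\rho(A)=|B|/\rho(B)=\Delta_f$.*

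**(b)** *If the family is in $N$-subgeneral position, then*
$$\Big\|\quad\bigl(q-(2N-n+1)-\varepsilon\bigr)T_f(r)\le\sum_{i=1}^q\frac1{d_i}N^{[L]}(r,Q_i(\mathbf f)).$$
*In particular the constant $2N$ is valid for every nonconstant $f$.*

**(c)** *If $f$ maps into a projective variety $V$, then $\Gamma\le(2\dim V-n+1)\Delta_V\le2\Delta_V\dim V$.*

*Proof.* (a) Take $\sigma=\Delta_f$ and $E=0$. If $[q]$ is incident, then $\Gamma\le n\Delta_f$. Otherwise equality forces $|A|/\rho(A)=\Delta_f$ for a maximizing pair, by the second term in (1). The third term then forces $|B|/\rho(B)=\Delta_f$.

(b) If $A$ is incident, then $X_A$ becomes empty after intersecting with $N+1-|A|$ further hypersurfaces. Hence $\dim X_A\le N-|A|$, that is, $|A|\le\rho(A)+N-n$. The case $A=\varnothing$ shows $N\ge n$. Take $\sigma=1$ and $E=N-n$.

(c) Define $V_A$ like $X_A$. Since $X_A\subset V_A$, an incident $A$ satisfies
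$$|A|\le\Delta_V(\dim V-\dim V_A)\le\Delta_V(\rho(A)+\dim V-n).$$
Take $\sigma=\Delta_V$ and $E=\Delta_V(\dim V-n)$. ∎

Thus Theorem 1.1 contains and improves the main theorem of [Q]. Part (b) also extends the Eremenko–Sodin theorem to moving targets, several variables and truncated counting functions.

Section 5 shows that the constants $2N-n+1$ and $(n+1)\sigma+2E$ (for $\sigma>0$) are optimal. Section 6 gives versions for number fields and for closed subschemes.

**Method.** Nochka's construction of weights uses the submodularity of codimension for linear spaces, which fails for hypersurfaces. We replace codimension by the Chow weight, which is a convex function. The new ingredients are a growth inequality for the Chow weight (Lemma 2.1) and a resulting substitute for submodularity (Lemma 3.1).

The passage from Chow weights to a second main theorem follows Evertse–Ferretti [EF], Ru [Ru] and Quang [Q]. Moving coefficients are handled by the device of Steinmetz [St].

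## 2. A growth inequality for Chow weights

In Sections 2 and 3, $Y\subset\mathbb P^{q-1}(\mathbb C)$ is an irreducible variety of dimension $n\ge1$ and degree $\delta$, contained in no coordinate hyperplane. The notions $Y_A$, $\rho$, "incident" and $\Gamma$ refer to the coordinate hyperplanes $y_i=0$. Singletons are incident and have $\rho=1$, while $[q]$ is not incident. We write $\mathbf 1_A$ for the indicator vector of $A$.

Identify $w\in\mathbb C^q$ with the linear form $y\mapsto w\cdot y$. Let $F(w_0,\dots,w_n)$ be the Chow form of $Y$. We use the following standard properties.

**(F1)** $F$ is homogeneous of degree $\delta$ in each $w_j$. It vanishes exactly when $w_0,\dots,w_n$ have a common zero on $Y$.

**(F2)** $F$ is a form of degree $\delta$ in the maximal minors of the matrix $(w_{ji})$. So transforming the rows $w_0,\dots,w_n$ by $g\in GL_{n+1}(\mathbb C)$ multiplies $F$ by $(\det g)^\delta$.

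**(F3)** If all arguments but one are fixed, then $F$ is either identically zero or a product of $\delta$ linear forms $w\mapsto w\cdot y$, with each $y$ in the affine cone over $Y$.

Property (F3) follows from (F1). If the $n$ fixed forms cut $Y$ in an infinite set, every hyperplane meets that set. Otherwise the zero locus in the remaining variable is a finite union of hyperplanes $w\cdot y=0$.

To a monomial $\prod w_{ji}^{\mu_{ji}}$ attach the vector $\mu=(\sum_j\mu_{ji})_{i\in[q]}$. The *normalized Chow weight* is
$$h(c)=\frac1\delta\max_\mu\ \mu\cdot c\qquad(c\in\mathbb R^q_{\ge0}),$$
where the maximum is over the monomials occurring in $F$. The function $h$ is piecewise linear, positively homogeneous, subadditive, and nondecreasing in each coordinate.

**Lemma 2.1.** *If $c\in\mathbb R_{\ge0}^q$, $\operatorname{supp}c\subset A$ and $t\ge0$, then*
$$h(c+t\mathbf 1_A)\ge h(c)+t\rho(A).$$

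*Proof.* Put $\rho=\rho(A)$. Let $G\ne0$ be the sum of the terms of $F$ with $\mu\cdot c=\delta h(c)$. It suffices to find a monomial of $G$ with $\mu(A)\ge\rho\delta$.

Since $\dim Y_A=n-\rho$, there are linear forms $l_1,\dots,l_{n+1-\rho}$ with no common zero on $Y_A$. (The list is empty if $Y_A=\varnothing$.) We may assume that they involve only the variables $y_i$ with $i\notin A$. Put
$$\Lambda_0=\operatorname{span}(y_i:i\in A),\qquad\Lambda=\Lambda_0+\operatorname{span}(l_1,\dots,l_{n+1-\rho}).$$

*Claim: $G$ does not vanish identically on $\Lambda^{n+1}$.*

Let $|y|_\Lambda$ be the maximum of the numbers $|y_i|$ for $i\in A$ and of the $|l_j(y)|$. By compactness there is $C_0\ge1$ such that $\max_i|y_i|\le C_0|y|_\Lambda$ on the cone over $Y$.

For $s\ge1$ let $D_s=\operatorname{diag}(s^{c_1},\dots,s^{c_q})$. This map fixes the coordinates outside $A$ and does not decrease the moduli of those in $A$. Hence $|D_sy|_\Lambda\ge|y|_\Lambda$, and on the cone over $Y$ we get $\max_i|(D_sy)_i|\le C_0|D_sy|_\Lambda$. If $\mathbb B$ is the unit ball of $\mathbb C^q$, it follows that
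$$\sup_{w\in\mathbb B}|w\cdot D_sy|\le C_1\sup_{w\in\mathbb B\cap\Lambda}|w\cdot D_sy|\tag{2}$$
for $y$ in that cone, with $C_1$ independent of $y$ and $s$.

Put $F_s=F(D_sw_0,\dots,D_sw_n)$ and fix all its arguments but one. By (F3), $F_s$ is then zero or a product of $\delta$ forms $w\cdot D_sy$. On $\mathbb B\cap\Lambda$, the sup norm of a product of $\delta$ linear forms is at least a fixed positive constant times the product of their sup norms. This holds by compactness, because a product of nonzero forms is nonzero. So (2) gives
$$\sup_{\mathbb B}|F_s|\le C_2\sup_{\mathbb B\cap\Lambda}|F_s|,$$
with $C_2$ independent of $s$ and of the fixed arguments. Applying this to each argument in turn, we obtain
$$\sup_{\mathbb B^{n+1}}|F_s|\le C_2^{\,n+1}\sup_{(\mathbb B\cap\Lambda)^{n+1}}|F_s|.$$
As $s\to\infty$, the polynomials $s^{-\delta h(c)}F_s$ converge to $G$. Hence $G$ satisfies the same inequality, which proves the claim.

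Choose $w_0,\dots,w_n\in\Lambda$ with $G(w_0,\dots,w_n)\ne0$. The transformation rule in (F2) passes to $F_s$ and hence to $G$. Since $\dim\Lambda/\Lambda_0\le n+1-\rho$, row operations allow us to assume that $w_0,\dots,w_{\rho-1}\in\Lambda_0$.

Some monomial of $G$ is nonzero at this point. In each of the first $\rho$ rows it has degree $\delta$ and involves only columns in $A$. Therefore $\mu(A)\ge\rho\delta$. ∎

The lemma with $c=0$ and $A=\{i\}$, together with monotonicity, gives
$$h(c)\ge\max_ic_i\qquad(c\in\mathbb R^q_{\ge0}).\tag{3}$$

## 3. Nochka weights on a projective variety

Define
$$\mathcal C=\{c\in\mathbb R^q_{\ge0}:\operatorname{supp}c\text{ is incident}\},\qquad\Omega=\{\omega\in\mathbb R_{\ge0}^q:\ \omega\cdot c\le h(c)\text{ for all }c\in\mathcal C\}.$$
The set $\mathcal C$ is a finite union of polyhedral cones on each of which $h$ is linear. So $\Omega$ is cut out in $\mathbb R^q_{\ge0}$ by finitely many of the inequalities $\omega\cdot c\le h(c)$, namely those for generators of these cones. It is bounded, because $\mathcal C$ contains the coordinate vectors.

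Given $\omega\in\Omega$, call a set *tight* if it is the support of some $c\in\mathcal C$ with $\omega\cdot c=h(c)$. Tight sets are incident, and the empty set is tight.

**Lemma 3.1.** *Let $A$ and $B$ be tight for $\omega\in\Omega$. Then*
$$\omega(A\cup B)\ge\rho(A\cup B).$$
*If $A\cup B$ is incident, then it is tight.*

*Proof.* Add two vectors that witness the tightness of $A$ and $B$. The sum $c$ has support $U=A\cup B$, and subadditivity gives $h(c)\le\omega\cdot c$. If $U$ is incident, then $c\in\mathcal C$, so equality holds and $U$ is tight.

For the first assertion we may assume $U\neq\varnothing$. Let $t>0$ be the largest number for which $U_t=\{i:c_i\ge t\}$ satisfies $\rho(U_t)=\rho(U)$. Put $c_i'=\max(c_i-t,0)$. By the maximality of $t$,
$$\rho(\operatorname{supp}c')<\rho(U)\le n+1,$$
so $c'\in\mathcal C$. Moreover $\operatorname{supp}c'\subset U_t$ and
$$c'+t\mathbf 1_{U_t}\le c\le c'+t\mathbf 1_U.$$
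By Lemma 2.1,
$$\omega\cdot c'+t\,\omega(U)\ge\omega\cdot c\ge h(c)\ge h(c'+t\mathbf 1_{U_t})\ge h(c')+t\rho(U)\ge\omega\cdot c'+t\rho(U).$$
Hence $\omega(U)\ge\rho(U)$. ∎

**Theorem 3.2.** *For any $a_1,\dots,a_q>0$ there are $\omega\in\Omega$ and $\tau>0$ such that $\omega_i\le\tau a_i$ for all $i$ and*
$$\frac{n+1}{\tau}+\sum_{i=1}^q\Big(a_i-\frac{\omega_i}\tau\Big)\le\Gamma.\tag{4}$$

*Proof.* We raise the coordinates of $\omega$ at the rates $a_i$, and freeze each coordinate when it enters a tight set. This is the progressive filling procedure familiar from polymatroid theory; compare [Fg].

Let $Z(\omega)$ be the union of the tight sets of $\omega$. Suppose we have $\omega\in\Omega$ and $\tau\ge0$ such that

* $Z=Z(\omega)$ is incident;
* $\omega_i\le\tau a_i$ for all $i$, with equality for $i\notin Z$.

By (3), the pair $(\omega,\tau)=(0,0)$ qualifies, with $Z=\varnothing$. By Lemma 3.1, $Z$ is itself tight. Also $Z\ne[q]$.

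For $\tau'\ge\tau$ define $\omega'_i=\omega_i$ for $i\in Z$ and $\omega'_i=\tau'a_i$ for $i\notin Z$. Take the largest $\tau'$ for which $\omega'\in\Omega$. The inequalities $\omega\cdot c\le h(c)$ that are equalities at $\omega$ involve only coordinates in $Z$, so they remain equalities at $\omega'$. Since finitely many inequalities define $\Omega$, we have $\tau'>\tau$, and some inequality involving a coordinate outside $Z$ is an equality at $\omega'$. Thus $Z(\omega')\supsetneq Z$.

If $Z(\omega')$ is incident, repeat the step with $(\omega',\tau')$. After at most $q$ steps the process stops. Renaming the last pair, we obtain $\omega\in\Omega$ and $\tau>0$ such that

* $Z(\omega)$ is not incident;
* $\omega_i\le\tau a_i$ for all $i$, with equality outside some tight set $Z$.

Let $A$ be a maximal tight set containing $Z$. Since $A\ne Z(\omega)$, there is a tight set $B\not\subset A$. By Lemma 3.1 and the maximality of $A$, the pair $(A,B)$ is separated. Lemma 3.1, applied to $(A,A)$, $(B,B)$ and $(A,B)$, gives
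$$\omega(A)\ge\rho(A),\qquad\omega(B)\ge\rho(B),\qquad\omega(A\cup B)\ge n+1.\tag{5}$$

Since $\omega_i=\tau a_i$ outside $A$, the left side of (4) equals
$$\Theta=a(A)+\frac{n+1-\omega(A)}\tau.$$
By (5), $n+1-\omega(A)\le\omega(B\setminus A)=\tau\,a(B\setminus A)$. Hence $\Theta\le a(A\cup B)$.

Again by (5),
$$\Theta\le a(A)+\frac{n+1-\rho(A)}{\tau},\qquad\frac1\tau\le\frac{a(A)}{\rho(A)},\qquad\frac1\tau\le\frac{a(B)}{\rho(B)}.$$
So $\Theta$ is also at most the second and third terms in (1). Therefore $\Theta\le\Gamma$. ∎

We now pass to forms of a fixed degree $u$. Let $H$ be the dimension of the degree $u$ part of the homogeneous coordinate ring of $Y$. Chardin [Ch] proved that $H\le\delta\binom{u+n}n$.

A *monomial basis* is a set $\mathcal B$ of exponent vectors $\alpha$, with $|\alpha|=u$, such that the monomials $y^\alpha$ form a basis of that space. Evertse and Ferretti [EF, Theorem 4.1] proved that for $u>\delta$ and $c\in\mathbb R^q_{\ge0}$,
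$$\frac1{uH}\max_{\mathcal B}\sum_{\alpha\in\mathcal B}\alpha\cdot c\ \ge\ \frac{h(c)}{n+1}-\frac{(2n+1)\delta}{u}\max_ic_i.\tag{6}$$

For $\eta\ge0$, call $c\in\mathbb R^q$ *$\eta$-admissible* if $c_i\ge-\eta$ for all $i$ and the set $\{i:c_i>\eta\}$ is incident.

**Proposition 3.3.** *There are numbers $b_i\in[0,a_i]$ and $\gamma>0$ with*
$$\gamma+\sum_i(a_i-b_i)\le\Gamma\tag{7}$$
*and with the following property. Let $k\ge2$ and $u\ge k(n+1)(2n+1)\delta$ be integers. For every $\eta$-admissible $c$ there is a monomial basis $\mathcal B$ such that*
$$b\cdot c\le\frac{k}{k-1}\,\frac{\gamma}{uH}\sum_{\alpha\in\mathcal B}\alpha\cdot c+O(\eta).\tag{8}$$
*The implied constant is independent of $c$ and $\eta$.*

*Proof.* Put $b=\omega/\tau$ and $\gamma=(n+1)/\tau$. Then (7) is (4).

If $c\in\mathcal C$, then $b\cdot c\le\gamma h(c)/(n+1)$. By (3), the right side of (6) is at least $(1-1/k)h(c)/(n+1)$. This gives (8) with no error term.

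In general, apply this case to the vector with entries $\max(c_i-\eta,0)$. It lies in $\mathcal C$ and differs from $c$ by at most $\eta$ in each coordinate. ∎

The statement of Proposition 3.3 does not involve the topology of $\mathbb C$. It therefore holds over any field that is abstractly isomorphic to $\mathbb C$.

## 4. Proof of Theorem 1.1

If $[q]$ is incident there is nothing to prove, so assume that it is not. Put $P_i=Q_i^{d/d_i}$ and $g_i=P_i(\mathbf f)$, and write $g^\alpha=\prod_i g_i^{\alpha_i}$.

### Step 1. The variety $Y$

Let $K$ be the algebraic closure of $\mathcal K$ inside $\mathcal M$. Its elements are small. Since $K$ is algebraically closed in $\mathcal M$ and has characteristic zero, $\mathcal M\otimes_K\overline K$ is a field. Hence the forms over $K$ that vanish at $\mathbf f$ generate a prime ideal over $\overline K=\overline{\mathcal K}$.

The zero set of this ideal lies in $X$. It has dimension $n$, because transcendence degree is unchanged by an algebraic extension of the base field. So it is a component of $X$. The components of $X$ are conjugate over $\mathcal K$, and the $Q_i$ are defined over $\mathcal K$. We may therefore replace $X$ by this component without changing $\rho$ or increasing the degree.

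The $P_i$ have no common zero on $X$, so $(P_1:\dots:P_q)$ is a finite morphism from $X$ onto a variety $Y\subset\mathbb P^{q-1}(\overline K)$. This variety has dimension $n$ and degree $\delta\le D$, and it lies in no coordinate hyperplane. Moreover $\dim Y_A=\dim X_A$ for all $A$.

The field $\overline K$ is algebraically closed of characteristic zero and has the cardinality of the continuum, so it is isomorphic to $\mathbb C$. Apply Proposition 3.3 to $Y$, with $k$ and $u$ as in Theorem 1.1. Then $H\le H_0$. By extension of scalars, $\mathcal B$ is a monomial basis exactly when $\{g^\alpha:\alpha\in\mathcal B\}$ is a $K$-basis of $\operatorname{span}_K\{g^\alpha:|\alpha|=u\}$.

### Step 2. The Wronskian

Fix a monomial basis $\mathcal B_0$, and expand every $g^\alpha$ with $|\alpha|=u$ in it. At most $\kappa$ coefficients occur. List them, with repetitions if needed, as $\psi_1,\dots,\psi_\kappa\in K$.

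Let $\mathcal L_j$ be the $\mathbb C$-span of the monomials of degree at most $j$ in the $\psi_i$. Put
$$p=k\kappa,\qquad s=\dim\mathcal L_{p-1},\qquad t=\dim\mathcal L_p.$$
Then
$$t\le\binom{p+\kappa}{\kappa},\qquad\frac ts\le1+\frac\kappa p=1+\frac1k.\tag{9}$$

The first inequality is clear. For the second, note that $\bigoplus_j\mathcal L_j$ is a graded quotient of a polynomial ring in $\kappa+1$ variables. The monomials outside an initial ideal form a basis of it, and this set of monomials is closed under taking divisors. Each such monomial of degree $p$ has exponent sum $p$. Dividing it by each variable that occurs in it, and counting with that variable's exponent, gives
$$pt\le\sum_{e}\sum_{i=0}^\kappa(e_i+1)=(p+\kappa)s,$$
where $e$ runs over the exponent vectors of the basis monomials of degree $p-1$.

Put $\ell=tH$. For fixed hypersurfaces we have $K=\mathbb C$ and $s=t=1$. So $\ell-1\le L$ in both the fixed and the moving case.

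Choose a basis $\beta_1,\dots,\beta_t$ of $\mathcal L_p$ whose first $s$ members span $\mathcal L_{p-1}$. The functions $\beta_jg^\alpha$ with $j\le t$ and $\alpha\in\mathcal B_0$ form a basis of an $\ell$-dimensional $\mathbb C$-space $U$.

For any monomial basis $\mathcal B$, the $sH$ functions
$$\beta_jg^\alpha\qquad(j\le s,\ \alpha\in\mathcal B)$$
lie in $U$ and are linearly independent over $\mathbb C$. Complete them to a basis $\varphi^{\mathcal B}_1,\dots,\varphi_\ell^{\mathcal B}$ of $U$ using members of the first basis. Then every $\varphi_i^{\mathcal B}$ has the form $\beta_jg^\alpha$ with $|\alpha|=u$.

By [Fu, Proposition 4.5] there are multi-indices $\nu_1,\dots,\nu_\ell$, with $|\nu_i|\le\ell-1$, that have two properties. The determinant $\det(\partial^{\nu_i}\varphi_j)$ is not identically zero for a basis $(\varphi_j)$ of $U$. It is multiplied by $\chi^\ell$ when all the $\varphi_j$ are multiplied by a nonzero $\chi\in\mathcal M$.

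Let $W$ be this determinant for one fixed basis. A change of basis multiplies it by a nonzero constant. It follows that
$$J_{\mathcal B}=\frac{W}{\varphi_1^{\mathcal B}\cdots\varphi_\ell^{\mathcal B}}$$
is a polynomial in expressions $\partial^\nu\phi/\phi$ with $\phi=\varphi_j^{\mathcal B}/\varphi_1^{\mathcal B}$. Each such $\phi$ satisfies $\|\ T(r,\phi)=O(T_f(r))$. The lemma on the logarithmic derivative [Vi] therefore gives
$$\|\quad m(r,J_{\mathcal B})=o(T_f(r)).\tag{10}$$

### Step 3. Error terms

For each non-incident $A$, the Nullstellensatz gives an integer $e\ge d$ and identities
$$f_j^{\,e}=\sum_{i\in A}R_{Aij}(\mathbf f)\,g_i\qquad(0\le j\le M),\tag{11}$$
where the $R_{Aij}$ are forms of degree $e-d$. By linear algebra we may take their coefficients in $K$.

Let $\Xi\subset K$ be the finite set consisting of the $\beta_j$ and the nonzero coefficients of all the $P_i$ and $R_{Aij}$. Below, $z$ is a point that avoids the zeros and poles of the finitely many nonzero functions involved. The letter $v$ denotes the order of vanishing along an irreducible analytic hypersurface of $\mathbb C^m$. Put
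$$\eta(z)=1+\sum_{\xi\in\Xi}\bigl|\log|\xi(z)|\bigr|,\qquad\eta(v)=\sum_{\xi\in\Xi}|v(\xi)|.$$
Outside a set of radii of finite measure, the spherical mean of $\eta(z)$ is $o(T_f(r))$. So is the counting function of the divisor with multiplicities $\eta(v)$.

All implied constants below are independent of $z$ and $v$. Set
$$\lambda=\frac k{k-1}\,\frac{\gamma}{suH}.$$

### Step 4. The estimate at a point

Let $c_i(z)=\log(\|\mathbf f(z)\|^d/|g_i(z)|)$. For a suitable constant $C$ we have $c_i(z)\ge-C\eta(z)$ for all $i$. By (11), we also have $\min_{i\in A}c_i(z)\le C\eta(z)$ for every non-incident $A$. Thus $c(z)$ is $C\eta(z)$-admissible. Choose $\mathcal B$ as in (8).

For $|\alpha|=u$,
$$\log|\beta_jg^\alpha|=ud\log\|\mathbf f\|-\alpha\cdot c(z)+O(\eta(z)).$$
Sum this over the basis $(\varphi_i^{\mathcal B})$, using $\alpha\cdot c(z)\ge-O(\eta(z))$ for the $\ell-sH$ members that were added to complete the basis. This gives
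$$s\sum_{\alpha\in\mathcal B}\alpha\cdot c(z)\le\ell ud\log\|\mathbf f\|-\log|W|+\log|J_{\mathcal B}|+O(\eta(z)).$$
Combining with (8), we obtain
$$d\Big(\sum_ib_i-\lambda\ell u\Big)\log\|\mathbf f\|\le\sum_ib_i\log|g_i|-\lambda\log|W|+\lambda\sum_{\mathcal B}\log^+|J_{\mathcal B}|+O(\eta(z)).\tag{12}$$
Here the last sum runs over all monomial bases.

### Step 5. The estimate along a divisor

Since $\mathbf f$ is reduced, $\min_jv(f_j)=0$. Hence $v(g_i)\ge-\eta(v)$. By (11), $\min_{i\in A}v(g_i)\le\eta(v)$ for every non-incident $A$. So the vector with entries
$$c_i(v)=\max\bigl(v(g_i)-(\ell-1),\,0\bigr)$$
is $\eta(v)$-admissible.

For $|\nu|\le\ell-1$ and $|\alpha|=u$ we claim that
$$v\bigl(\partial^\nu(\beta_jg^\alpha)\bigr)\ge\alpha\cdot c(v)-O(\eta(v)).\tag{13}$$
If $\eta(v)=0$, then $v(\beta_j)=0$ and all $v(g_i)\ge0$. The left side is then at least
$$\max\Big(\sum_i\alpha_iv(g_i)-(\ell-1),\,0\Big)\ge\alpha\cdot c(v).$$
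If $\eta(v)\ge1$, then (13) follows from $v(\partial^\nu\varphi)\ge v(\varphi)-(\ell-1)$ and $v(g_i)\ge c_i(v)-\eta(v)$.

Choose $\mathcal B$ as in (8) for $c(v)$, and compute $W$ in the basis $(\varphi_i^{\mathcal B})$. By (13) and $c(v)\ge0$,
$$v(W)\ge s\sum_{\alpha\in\mathcal B}\alpha\cdot c(v)-O(\eta(v)).$$
Hence $b\cdot c(v)\le\lambda v(W)+O(\eta(v))$, that is,
$$\sum_ib_iv(g_i)-\lambda v(W)\le\sum_ib_i\min\bigl(v(g_i),\ell-1\bigr)+O(\eta(v)).\tag{14}$$

### Step 6. Conclusion

Average (12) over the sphere of radius $r$. Jensen's formula, (10) and (14) give
$$\Big\|\quad\Big(\sum_ib_i-\lambda\ell u\Big)T_f(r)\le\sum_i\frac{b_i}dN^{[\ell-1]}(r,g_i)+o(T_f(r)).$$
Since $b_i\le a_i$ and $g_i=Q_i(\mathbf f)^{d/d_i}$, the sum on the right is at most $\sum_i(a_i/d_i)N^{[L]}(r,Q_i(\mathbf f))$.

By (9), the inequality $\gamma\le\Gamma$ and the choice of $k$,
$$\lambda\ell u=\frac{k}{k-1}\,\frac ts\,\gamma\le\gamma+\frac{2\gamma}{k-1}<\gamma+\varepsilon.$$
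By (7), $\sum_i b_i-\gamma\ge\sum_i a_i-\Gamma$. So the coefficient of $T_f(r)$ is strictly greater than $\sum_i a_i-\Gamma-\varepsilon$, and the difference absorbs the error term. This proves Theorem 1.1. ∎

## 5. Sharpness

The constants are already optimal for fixed hyperplanes. For $2N-n+1$ this is classical; the following example covers both constants. Let
$$f=(1:e^z:e^{z^2}:\dots:e^{z^n}):\mathbb C\to\mathbb P^n.$$
This curve is algebraically nondegenerate, and $T_f(r)\sim r^n/\pi$.

Let $Q_0=x_n$. For $R\ge n$, let $Q_1,\dots,Q_R$ be linear forms in $x_0,\dots,x_{n-1}$, any $n$ of which are independent. Then $N(r,Q_i(\mathbf f))=o(T_f(r))$ for every $i$. So no constant smaller than the total weight of the family can be valid.

An incident set is of one of two kinds.

* It contains at most $n-1$ of the indices $1,\dots,R$. Then its forms are independent.
* It contains at least $n$ of them. Then it cuts out the point $(0:\dots:0:1)$ and does not contain the index $0$.

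Take $R=N$ and repeat $Q_0$ exactly $N-n+1$ times. This gives $2N-n+1$ hyperplanes in $N$-subgeneral position. So Corollary 1.3(b) is sharp for all $N\ge n\ge1$. Adding general hyperplanes gives sharpness for every larger $q$.

Now let $\sigma>0$ and $E\ge0$. Give $Q_0$ the weight $\sigma+E$, and give each other $Q_i$ the weight $(n\sigma+E)/R$, with $R$ so large that this is at most $\sigma$. The hypothesis of Proposition 1.2 holds for both kinds of incident set, and the total weight is $(n+1)\sigma+2E$. So this constant is sharp too.

## 6. Diophantine approximation and closed subschemes

Let $\Bbbk$ be a number field and $S$ a finite set of places. Normalize the absolute values so that the product formula holds and $\operatorname{ht}(x)=\sum_v\log\|x\|_v$ is the absolute logarithmic height. For a form $Q$ over $\Bbbk$ put
$$m_S(Q,x)=\sum_{v\in S}\log\frac{\|x\|_v^{\deg Q}}{|Q(x)|_v}.$$
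The product formula gives
$$m_S(Q,x)\le\deg Q\cdot\operatorname{ht}(x)+O(1).\tag{15}$$

**Theorem 6.1.** *Let $X\subset\mathbb P^M$ be a geometrically irreducible projective variety of dimension $n\ge1$ over $\Bbbk$. Let $Q_1,\dots,Q_q$ be forms over $\Bbbk$ of degrees $d_i\ge1$, none vanishing identically on $X$. Let $a_i>0$, and define $\Gamma$ as in Section 1.3. For every $\varepsilon>0$,*
$$\sum_i\frac{a_i}{d_i}m_S(Q_i,x)\le(\Gamma+\varepsilon)\operatorname{ht}(x)$$
*for all $x\in X(\Bbbk)$ outside a proper Zariski closed subset. In $N$-subgeneral position one may replace $\Gamma$ by $2N-n+1$.*

For hyperplanes in $\mathbb P^n$, the last statement is due to Ru–Wong [RW].

*Proof.* By (15) and Northcott's theorem we may assume that $[q]$ is not incident. Define $P_i$, $Y$, $k$ and $u$ as in Section 4. Embed $\Bbbk$ in $\mathbb C$ and apply Proposition 3.3.

We use the Schmidt–Schlickewei subspace theorem [BG, Chapter 7] in the following form. Given $\varepsilon'>0$ and finitely many linear forms over $\Bbbk$ in $H$ variables,
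$$\sum_{v\in S}\max\sum_{l}\log\frac{\|w\|_v}{|l(w)|_v}\le(H+\varepsilon')\operatorname{ht}(w)$$
for all $w\in\mathbb P^{H-1}(\Bbbk)$ outside finitely many hyperplanes. Here $l$ runs over a basis chosen among the given forms, and the maximum is over all such bases.

Fix a monomial basis $\mathcal B_0$ and put $w(x)=(P(x)^\alpha)_{\alpha\in\mathcal B_0}$. The image of $X$ under $w$ lies in no hyperplane. Each $P(x)^\alpha$ with $|\alpha|=u$ is a linear form in $w(x)$. Since the $P_i$ have no common zero on $X$,
$$\log\|w(x)\|_v=ud\log\|x\|_v+O(1)\quad(v\in S),\qquad\operatorname{ht}(w(x))=ud\operatorname{ht}(x)+O(1).$$

By the Nullstellensatz, as in Step 4, the vector with entries $\log(\|x\|_v^d/|P_i(x)|_v)$ is $O(1)$-admissible for each $v\in S$. Apply (8) at each such $v$, and then the subspace theorem with $\varepsilon'=H/k$. Outside a proper closed subset we obtain
$$\sum_i\frac{b_i}{d_i}m_S(Q_i,x)\le\frac{k+1}{k-1}\gamma\operatorname{ht}(x)+O(1).$$
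Add the inequalities (15) with coefficients $(a_i-b_i)/d_i$, and use (7) and $2\gamma/(k-1)<\varepsilon$. Northcott's theorem removes the term $O(1)$. ∎

For an algebraic point $x$, define $m_S(Q,x)$ by extending each $|\cdot|_v$ to $\overline\Bbbk$ and averaging over the conjugates of $x$ over $\Bbbk$.

**Corollary 6.2.** *Let $V\subset\mathbb P^M$ be a closed subset defined over $\Bbbk$. Let $Q_1,\dots,Q_q$ be forms over $\Bbbk$ of degrees $d_i\ge1$, at most $N$ of which vanish at any point of $V(\overline\Bbbk)$. Let $e\ge1$ and $\varepsilon>0$. Then*
$$\sum_i\frac1{d_i}m_S(Q_i,x)\le(2eN+\varepsilon)\operatorname{ht}(x)$$
*for all but finitely many $x\in V(\overline\Bbbk)$ with $[\Bbbk(x):\Bbbk]\le e$ and $\prod_i Q_i(x)\ne0$.*

For $e=1$ this is the arithmetic analogue of the Eremenko–Sodin theorem. For distinct points on $\mathbb P^1$ it is Wirsing's theorem. The reduction to $e=1$ uses symmetric powers, as in Levin [Le].

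*Proof.* Let $e=1$, and suppose there are infinitely many exceptions. Their Zariski closure has a component $X$ of positive dimension. The exceptions are dense in $X$, so $X$ is geometrically irreducible and lies in none of the hypersurfaces. Proposition 1.2 with $\sigma=0$ and $E=N$ gives $\Gamma\le2N$ on $X$. This contradicts Theorem 6.1.

In general it suffices to treat points of degree exactly $e$. By (15) we may assume $q>N$. Consider the morphism
$$\Pi:(x_1,\dots,x_e)\longmapsto\prod_{j=1}^e\Big(\sum_{i=1}^qP_i(x_j)T_i\Big)$$
from $V^e$ to the projective space of forms of degree $e$ in $T_1,\dots,T_q$. Let $l_i$ be the linear form "coefficient of $T_i^e$". Then $l_i\circ\Pi=\prod_jP_i(x_j)$, so at most $eN$ of the $l_i$ vanish at any point of $\Pi(V^e)$.

If $x_1,\dots,x_e$ are the conjugates of $x$, their image $x'$ is $\Bbbk$-rational. The forms defining $\Pi$ have multidegree $(d,\dots,d)$ and no common zero on $V^e$. Hence
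$$\operatorname{ht}(x')=ed\operatorname{ht}(x)+O(1),\qquad m_S(l_i,x')=\frac{ed}{d_i}m_S(Q_i,x)+O(1).$$
Apply the case $e=1$ to $\Pi(V^e)$, with $\varepsilon/2$. It shows that the exceptional points $x$ have bounded height. By Northcott's theorem they are finite in number. ∎

Finally we treat the setting of [HL]. Let $\mathcal A$ be an ample divisor on $X$, and let $Z\subset X$ be a nonempty proper closed subscheme. Let $\pi$ be the blow-up along $Z$, with exceptional divisor $\mathcal E$. The Seshadri constant is
$$\epsilon_Z(\mathcal A)=\sup\{t\ge0:\pi^*\mathcal A-t\mathcal E\text{ is nef}\}.$$

**Corollary 6.3.** *Let $X$ be a geometrically irreducible projective variety of dimension $n\ge1$ over $\mathbb C$ or over $\Bbbk$. Let $Z_1,\dots,Z_q$ be nonempty proper closed subschemes, with weights $a_i>0$. Let $\sigma,E\ge0$, and suppose that*
$$\sum_{i:\,W\subset Z_i}a_i\le\sigma\operatorname{codim}W+E$$
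*for every irreducible closed subset $W$ over the algebraic closure. Put $C=(n+1)\sigma+2E+\varepsilon$, where $\varepsilon>0$.*

*Over $\mathbb C$, every holomorphic curve $f:\mathbb C\to X$ with Zariski dense image satisfies*
$$\Big\|\quad\sum_ia_i\,\epsilon_{Z_i}(\mathcal A)\,m_f(r,Z_i)\le C\,T_{f,\mathcal A}(r).$$
*Over $\Bbbk$, all $x\in X(\Bbbk)$ outside a proper closed subset satisfy*
$$\sum_ia_i\,\epsilon_{Z_i}(\mathcal A)\,m_S(Z_i,x)\le C\operatorname{ht}_{\mathcal A}(x).$$

For subschemes in $N$-subgeneral position in the sense of [HL], take $a_i=\sigma=1$ and $E=N-n$. This gives $C=2N-n+1+\varepsilon$.

*Proof.* Choose rational numbers $0<t_i<\epsilon_{Z_i}(\mathcal A)$. On the blow-up along $Z_i$, the divisor $\pi^*\mathcal A-t_i\mathcal E$ is ample. Also $\pi_*\mathcal O(-j\mathcal E)=\mathcal I_{Z_i}^j$ for large $j$. So for $j$ large and divisible, $j\mathcal A$ is very ample and the sections of $\mathcal O(j\mathcal A)\otimes\mathcal I_{Z_i}^{jt_i}$ have no common zero outside $Z_i$.

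Embed $X$ by $|j\mathcal A|$. For each $i$ choose $R$ general such sections. They define hyperplane sections $H_{i1},\dots,H_{iR}$, any $n+1$ of which meet only inside $Z_i$. In both settings the proximity functions satisfy
$$jt_i\,m(Z_i)\le m(H_{ih})+O(1)\qquad(1\le h\le R).$$

Give $H_{ih}$ the weight $a_i/R$. An irreducible set $W\not\subset Z_i$ lies in at most $n$ of $H_{i1},\dots,H_{iR}$. Given an incident set, take for $W$ a component of maximal dimension of its intersection. This shows that the new family satisfies the hypothesis of Proposition 1.2 with $\sigma$ and $E+n\sum_i a_i/R$.

Apply Theorem 1.1 together with the first main theorem, or apply Theorem 6.1, and divide by $j$. Taking $R$ large and each $t_i$ close to $\epsilon_{Z_i}(\mathcal A)$ gives the result. ∎

## References

[BG] E. Bombieri and W. Gubler, *Heights in Diophantine Geometry*, Cambridge Univ. Press, 2006.

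[CY] Q. Cai and C.-J. Yang, The second main theorem with moving hypersurfaces in subgeneral position, *AIMS Math.* 10 (2025), 8818–8826.

[Ch] M. Chardin, Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique, *Bull. Soc. Math. France* 117 (1989), 305–318.

[DQ] G. Dethloff and S. D. Quang, A new degenerated second main theorem for meromorphic mappings with hypersurfaces, arXiv:2609.17142.

[DT] G. Dethloff and T. V. Tan, Holomorphic curves into algebraic varieties intersecting moving hypersurface targets, *Acta Math. Vietnam.* 45 (2020), 291–308.

[ES] A. Eremenko and M. Sodin, The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory, *St. Petersburg Math. J.* 3 (1992), 109–129.

[EF] J.-H. Evertse and R. Ferretti, Diophantine inequalities on projective varieties, *Int. Math. Res. Not.* 2002, no. 25, 1295–1330.

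[Fg] S. Fujishige, Lexicographically optimal base of a polymatroid with respect to a weight vector, *Math. Oper. Res.* 5 (1980), 186–196.

[Fu] H. Fujimoto, Non-integrated defect relation for meromorphic maps of complete Kähler manifolds into $P^{N_1}(\mathbb C)\times\dots\times P^{N_k}(\mathbb C)$, *Japan. J. Math.* 11 (1985), 233–264.

[HL] G. Heier and A. Levin, A Schmidt–Nochka theorem for closed subschemes in subgeneral position, arXiv:2308.11460.

[Le] A. Levin, On the Schmidt subspace theorem for algebraic points, *Duke Math. J.* 163 (2014), 2841–2885.

[No] E. I. Nochka, On the theory of meromorphic curves, *Dokl. Akad. Nauk SSSR* 269 (1983), 547–552.

[Q] S. D. Quang, Meromorphic mappings into projective varieties with arbitrary families of moving hypersurfaces, *J. Geom. Anal.* 32 (2022), Paper 52; arXiv:2012.07840.

[QC] S. D. Quang and N. L. Chi, Meromorphic mappings into projective varieties intersecting arbitrary families of moving hypersurfaces, arXiv:2605.26034.

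[Ru] M. Ru, Holomorphic curves into algebraic varieties, *Ann. of Math.* 169 (2009), 255–267.

[RS] M. Ru and W. Stoll, The Cartan conjecture for moving targets, *Proc. Sympos. Pure Math.* 52, Part 2 (1991), 477–508.

[RW] M. Ru and P.-M. Wong, Integral points of $\mathbb P^n-\{2n+1$ hyperplanes in general position$\}$, *Invent. Math.* 106 (1991), 195–216.

[St] N. Steinmetz, Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes, *J. Reine Angew. Math.* 368 (1986), 134–141.

[Vi] A. Vitter, The lemma of the logarithmic derivative in several complex variables, *Duke Math. J.* 44 (1977), 89–104.
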